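\documentclass{amsart}
\usepackage{amssymb}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\pf}{\par\medskip\emph{Proof.}\enspace}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Homotopy categories of $\infty$-toposes]
{Homotopy categories of $\infty$-toposes\\ and their groups and spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the \emph{ordinary homotopy category} of an arbitrary $\infty$-topos, with no additional structure, determines its $\infty$-category of \emph{group objects} and its symmetric monoidal $\infty$-category of \emph{spectrum objects}.

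More generally, every equivalence between the homotopy categories of two $\infty$-toposes gives rise to an equivalence between their $\infty$-categories of \emph{objects with enough sections}. The proof uses acyclic groups to pack a finite homotopy coherent cube into a single object.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

\begin{enumerate}
\item A relative category can be localized in two ways. One gives its \emph{homotopy category}. The other, due to Dwyer and Kan \cite{DK}, gives an $\infty$-category. Barwick and Kan showed that every small $\infty$-category arises in the second way \cite{BK1,BK2}, and even from a \emph{partial model category} of relative functors with values in simplicial sets \cite{BK3}. The categories of all such relative functors, and their left exact localizations, are the \emph{model toposes} of Rezk \cite{R}. The $\infty$-categories which they present are the \emph{$\infty$-toposes} \cite{HTT}.

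\item How much of the second localization can be recovered from the first? For stable homotopy theories it is known that
\begin{itemize}
\item the homotopy category, even with its triangulation, does not in general determine the $\infty$-category \cite{Sl,DS},
\end{itemize}
although
\begin{itemize}
\item it does so for spectra \cite{Sw}, and derived categories of Grothendieck abelian categories have unique dg enhancements \cite{LO,CS}.
\end{itemize}
In the unstable setting, Grothendieck's ``inspiring assumption'' \cite{G} predicts that the homotopy category of spaces has no non-trivial self-equivalences. The general reconstruction theorems of Renaudin \cite{Re} and Arlin \cite{Ar} start from much more data, namely the homotopy categories of \emph{all} categories of diagrams and the functors between them.

\item We show that for an $\infty$-topos $\E$ the \emph{single} category $\Ho\E$ determines a large part of $\E$, including all of its stable homotopy theory. We assume nothing about $\E$. It need not be hypercomplete, have enough points, or come from an ordinary site.
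\end{enumerate}

\subsection{Some examples of objects with enough sections}\label{ex}

An object $X\in\E$ has \textbf{enough sections} if there is an effective epimorphism $\coprod_jV_j\to X$ in which each $V_j$ is a subobject of the terminal object. We write $\E_\flat\subset\E$ for the full subcategory of these objects. It contains
\begin{enumerate}
\item all \emph{pointed connected} objects and all \emph{constant} objects, whatever $\E$ is.
\end{enumerate}
It is all of $\E$ when $\E$ consists of
\begin{enumerate}\setcounter{enumi}{1}
\item the sheaves or the hypersheaves on a topological space,
\item the \emph{parametrized objects} of a presentable stable $\infty$-category \cite{Ho}. Here a subobject of a family is determined by a set of components of the base, and the zero section provides a point in each of them,
\item the \emph{$n$-excisive functors} $X$ from finite pointed spaces to spaces. Here $X(K)$ is a limit of values on joins of $K$ with non-empty finite sets. The map from $K$ to such a join factors through a cone, so a subobject containing $X(*)$ is all of $X$.
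\end{enumerate}

\subsection{The results}

Let $\E$ and $\F$ be $\infty$-toposes and let $\Phi\colon\Ho\E\to\Ho\F$ be any equivalence of ordinary categories. We prove that
\begin{enumerate}
\item \emph{there is an equivalence of $\infty$-categories $\E_\flat\simeq\F_\flat$ which induces $\Phi$ on every small subcategory} (\ref{main}),
\end{enumerate}
and deduce that
\begin{enumerate}\setcounter{enumi}{1}
\item \emph{$\E$ and $\F$ have equivalent $\infty$-categories of group objects, equivalent symmetric monoidal $\infty$-categories of spectrum objects, and the same shape} (\ref{cor}).
\end{enumerate}
In particular $\E\simeq\F$ in the cases \ref{ex}(ii)--(iv). We do not assert that $\E\simeq\F$ in general, and we do not consider $\infty$-categories $\F$ which are not $\infty$-toposes.

\subsection{Envelopes}

The problem is to show that $\Phi$ sends a homotopy coherent diagram to a diagram which can again be made coherent. For a single object there is nothing to do. Moreover a coherent structure passes to mapping objects, subobjects and quotients, all of which $\Phi$ turns out to preserve. We therefore construct, for a map $X\to Y$, one object $Z$ from which the map can be recovered by these operations. We call $Z$ an \emph{envelope} of the map. Iteration takes care of cubes, and a subdivision argument reduces all diagrams to cubes.

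Several ingredients have well-known ancestors. The use of acyclic groups goes back to Kan and Thurston \cite{KT}, and the infinite repetition in \ref{swindle} to \cite{Ma,BDH,HM}. Recovering a diagram from fixed points is in the spirit of Elmendorf \cite{El}, and \ref{fixed} is an unstable relative of the vanishing of $H^*(G;\mathbb ZG)$ for groups such as that of \cite{BG}. The argument with a majority operation in \ref{preserve} belongs to Taylor's theory of homotopy laws \cite{T}. The reduction from $\infty$-categories to ordinary indexing categories is also used in \cite{Ar}.

\subsection{Organization of the paper}

In \S\ref{s2} we collect what can be read off directly from a homotopy category. In \S\ref{s3} we state the main theorem and deduce it, and its consequences, from a \emph{lifting lemma}. That lemma is proved in \S\ref{s4} by means of an \emph{envelope lemma}, whose proof takes up \S\ref{s5}.

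\section{What the homotopy category detects}\label{s2}

In this section we fix our terminology and show that monomorphisms, epimorphisms and objects with enough sections are visible in $\Ho\E$.

\subsection{Conventions}\label{conv}

We follow \cite{HTT} and work in a fixed universe. Full subcategories are closed under equivalences, and ``small'' means essentially small. We write $[X,Y]=\pi_0\Map(X,Y)$. For a space $K$, the constant object $\colim_K1\in\E$ is denoted by $K_\E$ or just $K$. The functor $K\mapsto K_\E$ preserves colimits and finite limits.

A map $X\to Y$ is a \textbf{monomorphism} if every $\Map(T,X)\to\Map(T,Y)$ is an inclusion of components. It is an \textbf{epimorphism} if every $\Map(Y,T)\to\Map(X,T)$ is one. The second condition is much stronger than being an \emph{effective} epimorphism. Functors which preserve pushouts preserve epimorphisms.

A space is \textbf{acyclic} if it has the integral homology of a point, and a map is acyclic if its homotopy fibres are. We use the following two facts.
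\begin{enumerate}
\item Acyclic maps of spaces are epimorphisms \cite{Ra}. Hence, if $K$ is acyclic, $X\to X^K$ is a monomorphism for every $X\in\E$.
\item Every connected space receives an acyclic map from the classifying space of a discrete group \cite{KT}.
\end{enumerate}

\subsection{Two acyclic spaces}\label{AB}

Higman's group is infinite and has a finite acyclic complex as classifying space \cite{DV}. Let $H$ be the free product of two copies of it, and put
\[
\Gamma=\textstyle\bigcup_nH^n,\qquad A=B\Gamma,\qquad B=BH .
\]
Then $H$ is torsion-free, $H$ and $\Gamma$ have trivial centre, $A$ and $B$ are pointed acyclic spaces, and $B$ is a \emph{finite} complex.

\subsection{Trivial centralizers}\label{central}

\emph{Let $\varphi\colon N\to\Pi$ be a homomorphism of groups whose image has trivial centralizer. Then the map $1\to(B\Pi_\E)^{BN}$ given by $B\varphi$ is a monomorphism. In particular the component of $B\varphi$ in $\Map(BN_\E,B\Pi_\E)$ is contractible.}

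\pf For $T\in\E$ the space $\Map(T\times BN,B\Pi)$ is $1$-truncated. Its fundamental group at $B\varphi\circ\mathrm{pr}$ is the group of $N$-invariants in $[T,\Pi_\E]$, where $N$ acts by conjugation. An element of $[T,\Pi_\E]$ is a decomposition $T=\coprod_{g\in\Pi}T_g$. It is invariant iff $T_g=T_{\varphi(n)g\varphi(n)^{-1}}$ for all $n$ and $g$. As the summands are disjoint, this forces $T_g=\emptyset$ for $g\ne1$.\qed

\subsection{Objects with enough sections}\label{flat}

\emph{The subcategory $\E_\flat\subset\E$ is closed under colimits and finite products, and is presentable.}

\pf A colimit receives an effective epimorphism from the coproduct of its terms, and a product of two effective epimorphisms is one. This gives the first part. Let $X^\flat\subset X$ be the image of $\coprod_V\Map(V,X)\times V\to X$, where $V$ runs through the set of subobjects of $1$. The functor $X\mapsto X^\flat$ is accessible, and $X\in\E_\flat$ iff $X^\flat\to X$ is an equivalence. So $\E_\flat$ is accessible \cite[5.4.6.6]{HTT}, and it is cocomplete.\qed

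\subsection{Equivalences of homotopy categories}\label{preserve}

\emph{Every equivalence $\Phi\colon\Ho\E\to\Ho\F$ between homotopy categories of $\infty$-toposes preserves
\begin{enumerate}
\item products, coproducts and mapping objects $Y^X$,
\item monomorphisms,
\item epimorphisms, effective epimorphisms and objects with enough sections.
\end{enumerate}}

\pf The constructions in (i) keep their universal properties in the homotopy category.

For (ii), let $\Sub\in\E$ be the subobject classifier \cite[6.1.6.3]{HTT}. The formula $(x\wedge y)\vee(y\wedge z)\vee(z\wedge x)$ defines a map $\mu\colon\Sub^3\to\Sub$ with
\[
\mu(x,x,y)=\mu(x,y,x)=\mu(y,x,x)=x .
\]
By (i), each space $M=\Map(T,\Phi\Sub)$ has an operation satisfying these identities up to homotopy. Let $x\in M$ and $n\ge1$. The operation is null-homotopic on each of the three axes through $(x,x,x)$, so it is trivial on $\pi_n(M,x)^3$. On the diagonal it is homotopic to the identity. Thus $\pi_n(M,x)$ is trivial, and $\Phi\Sub$ is $0$-truncated.

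Now a point of a $0$-truncated object is a monomorphism, and its pullbacks are also pullbacks in the homotopy category. Every monomorphism of $\E$ is a pullback of $1\to\Sub$. Its image under $\Phi$ is therefore isomorphic to a pullback, formed in $\F$, of $1\to\Phi\Sub$.

For (iii), a map $X\to Y$ is an epimorphism iff all the maps $T^Y\to T^X$ are monomorphisms. It is an effective epimorphism iff it factors through no non-invertible monomorphism into $Y$. It remains to apply (i) and (ii) to $\Phi$ and its inverse.\qed

\section{The main theorem}\label{s3}

In this section and the next, $\E$ and $\F$ are $\infty$-toposes and $\Phi\colon\Ho\E\to\Ho\F$ is an equivalence of categories.

\subsection{A reconstruction theorem}\label{main}

\emph{There is an equivalence of $\infty$-categories $\Psi\colon\E_\flat\to\F_\flat$ such that, for every small full subcategory $\D\subset\E_\flat$, the functors $\Ho\Psi$ and $\Phi$ are naturally isomorphic on $\Ho\D$.}

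\medskip
Before proving this we note its consequences.

\subsection{Groups and spectra}\label{cor}

\emph{\begin{enumerate}
\item The $\infty$-categories of group objects of $\E$ and $\F$ are equivalent.
\item There is a symmetric monoidal equivalence $\Sp(\E)\simeq\Sp(\F)$.
\item For every $X\in\E_\flat$, the slices $\E_{/X}$ and $\F_{/\Phi X}$ have equivalent $\infty$-categories of group objects and of spectrum objects.
\item $\E$ and $\F$ have the same shape.
\item If every object of $\E$ has enough sections, then $\E\simeq\F$.
\end{enumerate}}

\pf Group objects in an $\infty$-topos are equivalent to pointed connected objects \cite[7.2.2.11]{HTT}. Those of $\E_{/X}$ are the retraction diagrams $X\to Y\to X$ whose first map is an effective epimorphism. If $X\in\E_\flat$, these lie in $\E_\flat$. By \ref{preserve}, $\Psi$ and its inverse preserve effective epimorphisms. This proves (i) and the first half of (iii).

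The stabilization of a presentable $\infty$-category is the colimit, among presentable $\infty$-categories, of the iterated suspension on its pointed objects \cite[1.4.2.24]{HA}. In an $\infty$-topos suspensions are connected. So the stabilization does not change if one passes to a presentable full subcategory of the pointed objects which is closed under colimits and contains the connected ones. This gives the second half of (iii), and shows that $\Sp(\E_\flat)\to\Sp(\E)$ is an equivalence. The latter functor is symmetric monoidal, as $\E_\flat\to\E$ preserves colimits and finite products (\ref{flat} and \cite[\S4.8.2]{HA}). Hence (ii).

The shape is the functor $K\mapsto\Map(1,K_\E)$, which can be computed in $\E_\flat$. Finally (v) follows from \ref{preserve}(iii).\qed

\subsection{Lifts}\label{lifts}

Let $I$ be an $\infty$-category. A \textbf{lift} of a functor $x\colon I\to\Ho\F$ is a functor $I\to\F$, together with an isomorphism between the composite $I\to\F\to\Ho\F$ and $x$. The lifts form the space $\Lift(x)$ of sections of
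\[
I\times_{\Ho\F}\F\longrightarrow I .
\]
We note that
\begin{enumerate}
\item if $I$ is a point, then $\Lift(x)$ is non-empty and connected, and
\item if $x$ sends every map to a \emph{contractible} component of a mapping space, then the displayed functor is an equivalence, so that $\Lift(x)$ is contractible.
\end{enumerate}
For $X\colon I\to\E$ we write $\Phi X$ for the composite $I\to\E\to\Ho\E\to\Ho\F$.

\medskip
The heart of \ref{main} is the following lemma, whose proof we defer to \S\ref{s4}.

\subsection{The lifting lemma}\label{lifting}

\emph{For every small $\infty$-category $I$ and every functor $X\colon I\to\E_\flat$, the functor $\Phi X$ has a lift.}

\subsection{Constant objects}\label{const}

Let $\K$ be a full subcategory of spaces containing the point. Let $\Theta$ be a functor to $\F$, defined on a full subcategory of $\E$ containing the $K_\E$ with $K\in\K$, and such that $\Theta1\simeq1$. The functor $K\mapsto K_\F$ is left Kan extended from the point. Hence there is an essentially unique natural map
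\[
\theta^\Theta_K\colon K_\F\longrightarrow\Theta(K_\E)\qquad(K\in\K).
\]

\emph{For every space $K$ there is a small set of spaces $\K(K)$, containing $K$ and the point, with the following property. If $\D$ is a full subcategory of an $\infty$-topos $\E$ which contains the corresponding constant objects, and $\Theta\colon\D\to\E$ is a lift of the projection $\D\to\Ho\E$, then $\theta^\Theta_K$ is an equivalence.}

\pf We let $\K(K)$ consist of the spaces which occur in this proof. Composing $\theta^\Theta_K$ with the given isomorphism $\Theta K\cong K$ yields $\tau_K\in[K_\E,K_\E]$, natural in $K$. We show that $\tau_K$ is the identity.

First let $K=BG$. Put $\Pi=G*H$, and let $N$ be the kernel of the projection $q\colon\Pi\to G$. The action of $G$ on $BN$ with homotopy orbits $B\Pi$ gives a colimit diagram $\delta\colon(BG)^\triangleright\to\E$ of constant objects. Every map in $\delta$ is induced by a homomorphism whose image contains a conjugate of $H$, and so has trivial centralizer. By \ref{central} and \ref{lifts}(ii) the two lifts $\Theta\delta$ and $\delta$ are therefore equivalent.

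It follows that $\tau_{BN}$ and $\tau_{B\Pi}$ are the components of a natural transformation $\delta\to\delta$. Thus $\tau_{B\Pi}$ is obtained by taking homotopy orbits of an equivariant self-map of $BN$. As $Bq$ is obtained in the same way from $BN\to1$, we get
\[
Bq=Bq\circ\tau_{B\Pi}=\tau_{BG}\circ Bq
\]
in $\Ho\E$. Since $q$ has a section, $\tau_{BG}=1$.

For a connected $K$ choose an acyclic map $e\colon BG\to K$. Then $\tau_Ke=e\tau_{BG}=e$, and $e$ is an epimorphism in $\E$, so $\tau_K=1$. In general use the inclusions of the components.\qed

\subsection{A proof of \ref{main}}

We first show that
\begin{enumerate}
\item \emph{on every small full subcategory $\D_0\subset\E_\flat$, $\Phi$ has a fully faithful lift.}
\end{enumerate}
Call a space \emph{relevant} if it is a mapping space of $\D_0$ or of $\Phi\D_0$. Let $\K$ be a small full subcategory of spaces which contains the point and all $\K(K)$ with $K$ relevant. Choose a small full subcategory $\D\subset\E_\flat$ which contains $\D_0$ and the objects
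\[
K_\E,\qquad K_\E\times X,\qquad\Phi^{-1}K_\F\qquad(K\in\K,\ X\in\D_0).
\]
By \ref{lifting} there are lifts $\Psi\colon\D\to\Phi\D$ of $\Phi$ and $\Psi'\colon\Phi\D\to\D$ of $\Phi^{-1}$. For relevant $K$, \ref{const} shows that both
\[
\theta_K^{\Psi'\Psi}=\Psi'(\theta_K^\Psi)\circ\theta_K^{\Psi'}
\qquad\text{and}\qquad
\theta_K^{\Psi\Psi'}=\Psi(\theta_K^{\Psi'})\circ\theta_K^{\Psi}
\]
are equivalences. As $\Ho\Psi'$ is fully faithful, $\theta^\Psi_K$ has a right and a left inverse, and so is an equivalence.

Let $X,Y\in\D_0$ and consider the map $\Map(X,Y)\to\Map(\Psi X,\Psi Y)$. Since $\Psi$ preserves products, we can form for $K\in\K$ the composite
\[
\Map(K_\E\times X,Y)\to\Map(\Psi K_\E\times\Psi X,\Psi Y)\to\Map(K_\F\times\Psi X,\Psi Y),
\]
in which the second map is induced by $\theta^\Psi_K$. This composite is $\Map(K,-)$ applied to our map, because both are natural in $K$ and they agree at the point. It is bijective on $\pi_0$ when $K$ is relevant. Taking for $K$ the source and the target of our map, we see that this map is a homotopy equivalence. This proves (i).

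\medskip
It remains to pass to all of $\E_\flat$. For a regular cardinal $\lambda$, let $\D_\lambda$ consist of the $\lambda$-compact objects of $\E_\flat$, and choose an equivalence $\Psi_\lambda\colon\D_\lambda\to\Phi\D_\lambda$ as in (i). Fix $\kappa$ such that $\E_\flat$ is $\kappa$-accessible. There is only a small set of equivalence classes of functors $\D_\kappa\to\Phi\D_\kappa$. Hence, for an unbounded collection of cardinals $\mu\ge\kappa$, the restrictions $\Psi_\mu|\D_\kappa$ are all equivalent to one functor $\Psi_0$. Let $\Psi\colon\E_\flat\to\F_\flat$ be the left Kan extension of $\Psi_0$.

Given $\lambda$, choose $\mu\ge\lambda$ in this collection so large that $\Psi\D_\lambda\subset\Phi\D_\mu$. There is a natural map $\Psi|\D_\mu\to\Psi_\mu$. An object $X\in\D_\lambda$ is the colimit of $(\D_\kappa)_{/X}$ in $\E_\flat$, and hence in $\D_\mu$. So $\Psi_\mu X$ is the colimit in $\Phi\D_\mu$ of the image of this diagram under $\Psi_0$. The object $\Psi X$ is its colimit in $\F_\flat$, and lies in $\Phi\D_\mu$. Therefore $\Psi X\to\Psi_\mu X$ is an equivalence.

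Thus $\Psi|\D_\lambda$ is a fully faithful lift of $\Phi$ for every $\lambda$. By \ref{preserve}(iii), $\Psi$ is essentially surjective.\qed

\section{A proof of the lifting lemma (\ref{lifting})}\label{s4}

In this section we
\begin{itemize}
\item show in \ref{subquot}--\ref{decode} that a lift of an envelope of a map gives a lift of the map, and
\item use this to lift cubes (\ref{cubes}) and then arbitrary diagrams (\ref{general}).
\end{itemize}

\subsection{Subobjects and quotients}\label{subquot}

\emph{Let $u\colon x\to y$ be a map of functors $I\to\Ho\F$, regarded as a functor on $[1]\times I$.
\begin{enumerate}
\item If the components of $u$ are monomorphisms of $\F$, then $\Lift(u)\to\Lift(y)$ is an equivalence.
\item If they are epimorphisms of $\F$, then $\Lift(u)\to\Lift(x)$ is an equivalence.
\item Let $Z\to U$ be an objectwise epimorphism in $\Fun(I,\F)$. If a map $Z\to Y$ factors through it objectwise, then it factors through it, in an essentially unique way.
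\end{enumerate}}

\pf Let $\mathcal M\subset\Fun([1],\F)$ and $\mathcal M'\subset\Fun([1],\Ho\F)$ be spanned by the monomorphisms of $\F$. The space of maps in $\mathcal M$ from $X\to Y$ to $X'\to Y'$ consists of those components of $\Map(Y,Y')$ on which the composite $X\to Y'$ factors through $X'$. The set of maps in $\mathcal M'$ is the set of these components. So the target functors give an equivalence $\mathcal M\simeq\mathcal M'\times_{\Ho\F}\F$, which implies (i). Statement (ii) is dual.

In (iii), the map $\Map(U,Y)\to\Map(Z,Y)$ is the end of the inclusions of components $\Map(U_i,Y_j)\to\Map(Z_i,Y_j)$. It is therefore an inclusion of components, with the asserted image.\qed

\subsection{Envelopes}\label{env}

Let $M$ be a small category and $f\colon X\to Y$ a map in $\Fun(M,\E)$. A diagram $Z\in\Fun(M,\E)$ is an \textbf{envelope} of $f$ if there are diagrams $U$ and $Z'$ and maps
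\[
m\colon X\to U^A,\quad m'\colon Z'\to Z^B,\quad e\colon Z\to Y,\quad e'\colon Z'\to U,\quad g\colon U\to Y
\]
such that
\begin{enumerate}
\item $m$ and $m'$ are objectwise monomorphisms,
\item $e$ and $e'$ are objectwise epimorphisms, and
\item $f\simeq g\circ\ev\circ m$ and $g\circ e'\simeq e\circ\ev\circ m'$.
\end{enumerate}
Here $A$ and $B$ are as in \ref{AB}, and $\ev$ denotes evaluation at the base point.

\subsection{Lifting a map from its envelope}\label{decode}

\emph{Given such data there are, for all subcategories $M'\subset M$, functions
\[
D\colon\pi_0\Lift(\Phi Z|M')\longrightarrow\pi_0\Lift(\Phi f|M')
\]
which commute with restriction.}

\pf Fix maps $1\to\Phi A$ and $1\to\Phi B$ representing the images of the base points. Let $\tilde Z$ be a lift of $\Phi Z|M'$. By \ref{preserve}(i), $\tilde Z^{\Phi B}$ is a lift of $\Phi(Z^B)|M'$. Using \ref{preserve} and \ref{subquot}(i),(ii), we obtain one after the other essentially unique lifts
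\[
\tilde e\colon\tilde Z\to\tilde Y,\qquad
\tilde m'\colon\tilde Z'\to\tilde Z^{\Phi B},\qquad
\tilde e'\colon\tilde Z'\to\tilde U,\qquad
\tilde m\colon\tilde X\to\tilde U^{\Phi A}.
\]
By \ref{env}(iii), the composite $\tilde e\circ\ev\circ\tilde m'$ factors objectwise through $\tilde e'$. By \ref{subquot}(iii) it has an essentially unique factorization $\tilde g\circ\tilde e'$. The map $\tilde g$ lifts $\Phi g$, since the components of $\tilde e'$ can be cancelled in $\Ho\F$. So $\tilde g\circ\ev\circ\tilde m$ is a lift of $\Phi f$, and we define $D[\tilde Z]$ to be its class. Every step is unique up to equivalence and commutes with restriction.\qed

\medskip
Let $Q_k$ be the poset of finite subsets of $\{k,k+1,\dots\}$, ordered by \emph{reverse} inclusion. Then $Q_k=[1]\times Q_{k+1}$, so that a diagram on $Q_k$ is a map of diagrams on $Q_{k+1}$. In \S\ref{s5} we will prove

\subsection{The envelope lemma}\label{envlemma}

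\emph{For every $X^0\colon Q_0\to\E_\flat$ there are diagrams $X^k\colon Q_k\to\E$ $(k\ge1)$ such that $X^{k+1}$ is an envelope of $X^k$ for all $k\ge0$.}

\subsection{Lifting cubes}\label{cubes}

\emph{For every $X^0\colon Q_0\to\E_\flat$, the functor $\Phi X^0$ has a lift.}

\pf For $k\le n$ let $Q_{k,n}\subset Q_k$ consist of the subsets of $\{k,\dots,n-1\}$. From \ref{envlemma} and \ref{decode} we get functions
\[
D_k\colon\pi_0\Lift(\Phi X^{k+1}|Q_{k+1,n})\longrightarrow\pi_0\Lift(\Phi X^k|Q_{k,n})\qquad(k<n).
\]
The poset $Q_{n,n}$ is a point, so $\pi_0\Lift(\Phi X^n|Q_{n,n})$ has exactly one element $*_n$. Put
\[
\xi_n=D_0\cdots D_{n-1}(*_n)\in\pi_0\Lift(\Phi X^0|Q_{0,n}).
\]
The restriction of $D_n(*_{n+1})$ to $Q_{n,n}$ can only be $*_n$. As the $D_k$ commute with restriction, $\xi_{n+1}$ restricts to $\xi_n$.

Since $Q_0=\bigcup_nQ_{0,n}$, the space $\Lift(\Phi X^0)$ is the homotopy limit of the tower of the spaces $\Lift(\Phi X^0|Q_{0,n})$. A tower with a compatible sequence of components has a non-empty homotopy limit.\qed

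\subsection{Lifting arbitrary diagrams}\label{general}

Every small $\infty$-category is a localization of a poset (\cite[6.1]{BK1} with \cite[1.8]{BK2}, or \cite[Tag 02MD]{Ke}). For a poset $R$, let $\sd R$ be its initial subdivision \cite[\S4]{BK1}, that is, the poset of its non-empty finite chains under reverse inclusion.

The functor $\min\colon\sd R\to R$ is a localization. To see this, call a map of $\sd R$ a weak equivalence if it preserves the minimum. In degree $k$, the simplicial nerve of this relative category is a disjoint union indexed by the sequences $r_0\le\dots\le r_k$. The summand is the nerve of the poset of all $\sigma_0\supset\dots\supset\sigma_k$ with $\min\sigma_i=r_i$. This poset has the terminal object $\sigma_i=\{r_i,\dots,r_k\}$. So $\min$ induces a Reedy equivalence of simplicial nerves, and \cite[1.8]{BK2} applies.

Now let $X\colon I\to\E_\flat$ be given. Choose a localization $R\to I$ with $R$ a poset, and put $J=\sd\sd R$. An element $\sigma\in J$ is a chain of chains. Let $c(\sigma)\in Q_0$ be the set of their cardinalities. Every non-empty subset of $c(\sigma)$ is of the form $c(\sigma')$ for exactly one subchain $\sigma'\subset\sigma$. So $c\colon J\to Q_0-\{\emptyset\}$ is a discrete opfibration, and the left Kan extension of $X|J$ along it is
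\[
X^0(q)=\coprod_{c(\sigma)=q}X(\sigma).
\]
Extend it to the terminal object of $Q_0$ by $X^0(\emptyset)=1$.

By \ref{flat} and \ref{cubes}, $\Phi X^0$ has a lift. The unit $X|J\to X^0c$ is objectwise the inclusion of a summand, hence a monomorphism. By \ref{preserve}(ii) and \ref{subquot}(i), $\Phi X|J$ therefore has a lift. This lift inverts every map which becomes invertible in $I$, because that can be checked in $\Ho\F$. It thus descends along the localization $J\to I$, together with its isomorphism, to a lift of $\Phi X$.\qed

\section{A proof of the envelope lemma (\ref{envlemma})}\label{s5}

An envelope is built in two steps. We construct
\begin{itemize}
\item the object $U$ in \ref{pin}, using the fixed point computation \ref{fixed}, and
\item the objects $Z$ and $Z'$ in \ref{Z} and \ref{Zprime}, using the homology computation \ref{swindle}.
\end{itemize}
The second step takes place in simplicial sets and is carried over to $\E$ in \ref{end}.

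\subsection{Fixed points of a wedge}\label{fixed}

\emph{For every pointed object $V$ of an $\infty$-topos, the homotopy fixed point object $(\Gamma_+\wedge V)^{h\Gamma}$ is terminal.}

\pf For an object $P$ with an endomorphism $u$, let $\Fix(P,u)$ be the equalizer of $1$ and $u$. Let $\Tel(P,u)$ be the colimit of $P\xrightarrow{u}P\xrightarrow{u}\cdots$. The self-map of $\Fix(P,u)$ induced by $u$ is homotopic to the identity, and finite limits commute with filtered colimits. Hence
\[
\Fix(P,u)\simeq\Fix(\Tel(P,u),u).\tag{$*$}
\]

Put $W=\Gamma_+\wedge V$. Then $W^{h\Gamma}=\lim_nW^{hH^n}$, so it suffices to show that each map of this tower factors through the terminal object.

Let $t\ne1$ lie in the $(n+1)$-st factor of $\Gamma$. It has infinite order and commutes with $H^n$. The set $\Gamma$ is free under $\langle t\rangle\times H^n$. It is thus isomorphic to $\mathbb Z\times R$, where $R$ is an $H^n$-set and $t$ adds $1$ to the first coordinate. Put
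\[
P=\bigl((\mathbb N\times R)_+\wedge V\bigr)^{hH^n}.
\]
This object has two endomorphisms $t$ and $s$. The first adds $1$ to the first coordinate. The second subtracts $1$ from it and sends $\{0\}\times R$ to the base point. Clearly $st\simeq1$. As $BH^n$ is a finite complex, $(-)^{hH^n}$ commutes with filtered colimits, so that
\[
\Tel(P,t)\simeq W^{hH^n}\qquad\text{and}\qquad\Tel(P,s)\simeq1 .
\]
By $(*)$, the map $W^{hH^{n+1}}\to W^{hH^n}$ factors as
\[
W^{hH^{n+1}}\longrightarrow\Fix(W^{hH^n},t)\simeq\Fix(P,t)\xrightarrow{\ j\ }P\longrightarrow W^{hH^n}.
\]
From $tj\simeq j$ we get $sj\simeq stj\simeq j$. So $j$ factors through $\Fix(P,s)$, which is terminal by $(*)$.\qed

\subsection{The object $U$}\label{pin}

For a map $f\colon X\to Y$ in an $\infty$-topos $\E$, form the pushout
\[
U=(X\times A)\amalg_X(X\times Y)
\]
along the base point of $A$ and the graph of $f$. Let $g\colon U\to Y$ be $f\circ\mathrm{pr}$ on $X\times A$ and the projection on $X\times Y$. Let $m\colon X\to U^A$ be adjoint to $X\times A\to U$. Then $g\circ\ev\circ m\simeq f$, and

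\medskip
\emph{the map $m$ is a monomorphism.}

\pf The projection $X\times Y\to X$ induces a retraction $U\to X\times A$. By descent, $\E_{/X\times A}$ is the $\infty$-category of objects of $\E_{/X}$ with a $\Gamma$-action. Under this equivalence $U$ corresponds to $\Gamma_+\wedge V$, where $V$ is $X\times Y$ pointed by the graph.

The map $X\to X^A\times A^A$ adjoint to the identity of $X\times A$ is a monomorphism, by \ref{conv}(i) and \ref{central}. The pullback of $U^A\to X^A\times A^A$ along it is the object $(\Gamma_+\wedge V)^{h\Gamma}$ of $\E_{/X}$. By \ref{fixed} this object is $X$ itself. So $m$ is a base change of a monomorphism.\qed

\subsection{Coloured sets}\label{swindle}

For a space $F$, let $C(F)$ be the $\infty$-groupoid of countable sets $T$ with a \textbf{colouring} $T\to F$. It is the disjoint union of the spaces $(F^n)_{h\Sym_n}$ for $n\le\omega$, where $\Sym_n$ is the full symmetric group. The component of a coloured set is determined by how many of its elements lie over each component of $F$. Disjoint union is a multiplication on $C(F)$ which is associative and commutative up to homotopy.

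Let $S\to F$ be a map from a set which meets every component. It colours the set $\Lambda=S\times\omega_1$. Let $L$ run through the directed poset of countable subsets of $\Lambda$.

\medskip
\emph{Let $C_L\subset C(F)$ be unions of components, not all empty, such that for $L\subset L'$ disjoint union with $L'-L$ maps $C_L$ into $C_{L'}$. Then for every field $k$ the direct limit of the $H_*(C_L;k)$ is $k$, concentrated in degree $0$.}

\pf For a countable $R\subset\pi_0F$, let $D_R$ be the component of those coloured sets which meet every member of $R$ infinitely often and meet no other component. It is closed under disjoint union and under the map $\sigma(T)=T\times\mathbb N$. Moreover $\sigma(T)\cong T\amalg\sigma(T)$, naturally in $T$. Let $\epsilon\in H_0(D_R;k)$ be the class of a point, so that $\epsilon^2=\epsilon=\sigma\epsilon$.

We show by induction on $n>0$ that $\epsilon x=0$ for all $x\in H_n(D_R;k)$. The diagonal sends $x$ to $x\otimes\epsilon+\epsilon\otimes x+\sum x'\otimes x''$, where the $x'$ have degree strictly between $0$ and $n$. Hence
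\[
\sigma x=x\,\epsilon+\epsilon\,\sigma x+\textstyle\sum x'\,\sigma x''.
\]
Multiplying by $\epsilon$ and using the induction hypothesis gives $\epsilon\,\sigma x=\epsilon x+\epsilon\,\sigma x$, as required.

Finitely many components of $C_L$ involve only a countable set $R$ of components of $F$. As $\omega_1$ is uncountable, we can choose $L\subset L'\subset L''$ such that $L'-L$ and $L''-L'$ lie in $D_R$. The passage to $L'$ maps the given components into $D_R$, and the passage to $L''$ multiplies by $\epsilon$. So in the direct limit all points become homologous and all classes of positive degree vanish.\qed

\subsection{The object $Z$}\label{Z}

A \textbf{marking} of a simplicial set $X$ is a map from a set $S$ to the vertices of $X$ which meets every component. Maps of marked simplicial sets are required to be \emph{injective} on the marking sets. We call such a map a weak equivalence if it is one of simplicial sets and is bijective on the marking sets.

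Let $f\colon(X,S)\to(Y,S')$ be a map of marked simplicial sets. Form $g\colon U\to Y$ as in \ref{pin}. This is a homotopy pushout, as the maps involved are injective. Replace $g$ functorially by a Kan fibration. The map $S\times Y\to X\times Y\to U$ lies over $Y$ and meets every component of $U$. It therefore meets every component of every fibre of $g$.

Put $\Lambda=S\times\omega_1$. For a countable $L\subset\Lambda$ let $U^L_Y$ be the $L$-fold fibre power of $U$ over $Y$. For $L\subset L'$, the map $S\times Y\to U$ supplies the missing coordinates of a map $U_Y^L\to U_Y^{L'}$, which is equivariant for $\Sym_L\subset\Sym_{L'}$. Define
\[
Z=\colim_L\;E\Sym_L\times_{\Sym_L}U^L_Y .
\]
The projection $e\colon Z\to Y$ is a Kan fibration. If $F$ is the fibre of $g$ over a vertex, then the corresponding fibre of $e$ is $\colim_L(F^L)_{h\Sym_L}$. By \ref{swindle},
\begin{enumerate}
\item \emph{the map $e$ is acyclic.}
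\end{enumerate}
The term $L=\emptyset$ gives a section of $e$. Since the fibres of $e$ are connected, $S'\to Y\to Z$ is a marking. Because maps are injective on marking sets, they induce inclusions of the sets $\Lambda$, and
\begin{enumerate}\setcounter{enumi}{1}
\item \emph{the marked simplicial set $Z$ is a functor of $f$ which preserves weak equivalences.}
\end{enumerate}

There is also a natural covering space
\[
\hat Z=\colim_L\;E\Sym_L\times_{\Sym_L}(U^L_Y\times\Lambda)\longrightarrow Z .
\]
It has a natural map $\chi\colon\hat Z\to U$ over $Y$, which reads off the colour of an element of $\Lambda$. On $L$ this is the corresponding coordinate, and outside $L$ it is given by $S\times Y\to U$.

\subsection{The object $Z'$}\label{Zprime}

We now work in the $\infty$-category of spaces. By \ref{conv}(i), the fibrewise mapping space $Z^B\times_{Y^B}Y$ is a union of components of $Z^B$. Since $B$ is finite, its fibre over a point of $Y$ is
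\[
\colim_L\Map\bigl(B,(F^L)_{h\Sym_L}\bigr).
\]
A map $B\to C(F)$ is the same as a countable $H$-set $T$ with a map $T_{hH}\to F$. Call it \textbf{special} if
\begin{itemize}
\item $T$ consists of one free orbit and some fixed points, and
\item for each fixed point $t$, the map $B=\{t\}_{hH}\to F$ is null-homotopic.
\end{itemize}
These are conditions on the pullback of $\hat Z$ to $B$ and on $\chi$, so they are invariant under deformation over $Y$. They are preserved by the transition maps and by the functoriality in $f$, which only compose the colouring with a map and add fixed points of constant colour. The special maps thus form a natural union of components
\[
m'\colon Z'\longrightarrow Z^B .
\]

Pull $\hat Z$ back to $B\times Z'$ and let $O$ be the part which corresponds to the free orbit. The fibres of $O\to Z'$ are universal covers of $B$, so this map is an equivalence. We obtain a natural map
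\[
e'\colon Z'\xleftarrow{\ \simeq\ }O\xrightarrow{\ \chi\ }U .
\]
Both $g\circ e'$ and $e\circ\ev\circ m'$ are the projection $Z'\to Y$. Finally

\medskip
\emph{the map $e'$ is acyclic.}

\pf It suffices to consider the fibres over a point of $Y$. For finite $L$ there are no special maps. For infinite $L$, a special map consists of the following independent data:
\begin{itemize}
\item a free transitive $H$-set; these form the space $B$,
\item a map to $F$ from its contractible space of homotopy orbits; these form the space $F$,
\item a countable set with a map to the space of null-homotopic maps $B\to F$; this last space is $F$ by \ref{conv}(i), so these form the space $C(F)$.
\end{itemize}
The map $e'$ is the projection to the second factor. Each of its fibres is therefore a filtered colimit of spaces $B\times C(F)$, along maps homotopic to disjoint union with $L'-L$. The colimit is non-empty, since $S\ne\emptyset$ if $F\ne\emptyset$. As $B$ is acyclic, \ref{swindle} shows that it has the homology of a point over every field.\qed

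\subsection{Completion of the proof}\label{end}

Write $\E$ as a left exact localization $\ell\colon\mathcal P\to\E$ of the presheaves on a small $\infty$-category, with fully faithful right adjoint $y$. By \ref{general} that small $\infty$-category is the localization of a relative category $(\boldsymbol C,\boldsymbol W)$. So $\mathcal P$ consists of the functors from $\boldsymbol C\op$ to spaces which invert $\boldsymbol W$. In other words it is presented by the partial model category of relative functors considered in \cite{BK3}. Limits and colimits in $\mathcal P$ are computed objectwise.

Let $X^0\colon Q_0\to\E_\flat$ be given. For each $q\in Q_0$ choose an effective epimorphism $\coprod_{j\in J_q}V_j\to X^0(q)$ with $V_j\subset1$, and put
\[
S(q)=\coprod_{q'\supset q}\ \coprod_{j\in J_{q'}}yV_j .
\]
The values of each presheaf $yV_j$ are empty or a point. Hence $S$ is a diagram of sets on $Q_0\times\boldsymbol C\op$ in which \emph{all maps are injective}.

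There is an obvious map $S\to yX^0$. Let $P^0\subset yX^0$ be its image. The functor $\ell$ preserves images and $\ell S\to X^0$ is objectwise an effective epimorphism, so $\ell P^0\simeq X^0$. Represent $P^0$ by an injectively fibrant diagram of simplicial sets on the ordinary category $Q_0\times\boldsymbol C\op$. Then $S\to P^0$ is represented by an actual map of diagrams. We thus have a functor from $Q_0\times\boldsymbol C\op$ to marked simplicial sets which sends $\boldsymbol W$ to weak equivalences.

Suppose that $P^k$ is such a functor on $Q_k\times\boldsymbol C\op$. Regard it as a map $f$ of diagrams on $Q_{k+1}\times\boldsymbol C\op$, and let $P^{k+1}$ be the result of applying the construction $Z$ objectwise. By \ref{Z}(ii) this is again such a functor. The accompanying diagrams $U$ and $Z'$ also invert $\boldsymbol W$, since their constructions are homotopy invariant.

Put $X^k=\ell P^k$. We check that $X^{k+1}$ is an envelope of $X^k$.
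\begin{itemize}
\item The maps $e$ and $e'$ are objectwise acyclic, and hence are epimorphisms in $\mathcal P$. They remain so under $\ell$, which preserves pushouts.
\item The map $m'$ is objectwise an inclusion of components. As $\ell$ is left exact and $B$ is finite, it gives a monomorphism $\ell Z'\to\ell(Z^B)\simeq(\ell Z)^B$.
\item As $\ell$ preserves colimits and finite products, $\ell U$ is the object which \ref{pin} associates with $\ell f$. Applying \ref{pin} \emph{in $\E$} gives the monomorphism $m$.
\end{itemize}
The two relations \ref{env}(iii) were noted in \ref{pin} and \ref{Zprime}. This proves \ref{envlemma}, and with it \ref{lifting} and \ref{main}.\qed

\end{document}
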